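# Whispering gallery eigenfunctions in generic strictly convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Dirichlet Laplacian on a smooth strictly convex domain in $\mathbb R^n$, $n\ge2$. Quasimodes concentrating on the gliding rays of the boundary are classical, but they need not be close to eigenfunctions. We show that a Baire generic domain has exact eigenfunctions of frequency $\lambda$ that live in a boundary layer of width $\lambda^{-2/3}$ and are $O(\lambda^{-\infty})$ in the interior. In particular, a generic strictly convex domain is not quantum uniquely ergodic. Moreover, infinitely many frequency windows of length $O(\lambda^{1/3})$ contain at least $c\lambda^{n-5/3}$ such eigenfunctions, and this order is optimal. No assumption is made on the geodesic flow of the boundary.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge 2$, be a bounded convex domain whose boundary $Y=\partial\Omega$ is smooth and has positive principal curvatures. We consider the eigenvalue problem
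$$-\Delta u=\lambda^2u\ \text{ in }\Omega,\qquad u=0\ \text{ on }Y,\qquad \|u\|_{L^2(\Omega)}=1. \tag{1.1}$$
A billiard trajectory that leaves $Y$ at a small angle makes many short reflections and follows a geodesic of $Y$, called a gliding ray. The goal of this work is to decide whether (1.1) has solutions that concentrate on these rays as $\lambda\to\infty$. Such solutions are called *whispering gallery modes*.

For the disc they were found by Rayleigh [14]. For general convex planar domains, asymptotic solutions were constructed by Keller and Rubinow [7] and by Lazutkin [8]. In higher dimensions, Popov [12] constructed quasimodes near a closed gliding ray. Popov and Vodev [13] constructed quasimodes for the transmission problem on the whole gliding set.

These constructions are sometimes quoted as results on eigenfunctions, but they give approximate solutions only; see [19]. As Arnold pointed out in [1], a quasimode can be far from every eigenfunction. In our setting, a boundary state could resonate with interior states and be spread over many eigenfunctions. To our knowledge, exact whispering gallery modes have been obtained only from a rotational symmetry or a separation of variables. Nguyen and Grebenkov [11] prove localization in discs, balls and ellipses, and they ask how large the class of domains with localized eigenfunctions is.

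The closest results that pass from quasimodes to eigenfunctions use the variation of eigenvalues with a parameter. Hassell [4] introduced this method to show that almost every stadium is not quantum uniquely ergodic. For families of KAM Hamiltonians on closed manifolds, Gomes [2] disproved quantum ergodicity, and Gomes and Hassell [3] obtained positive mass on invariant tori in dimension two. Most recently, Li and Zworski [9] obtained exact bouncing ball modes in almost every stretched stadium. All these results rely on invariant tori or on a flat part of the domain. Neither need exist near the boundary of a convex body in dimension $n\geq3$. In this work we show that whispering gallery modes exist for generic domains in every dimension, with all of their mass in the boundary layer.

### Main results

Let $\mathcal O$ be the set of domains as above, and let $\nu$ denote the outward unit normal. We use the $C^\infty$ topology: the domains near $\Omega$ are those bounded by graphs $\{y+\rho(y)\nu(y)\}$ with $\rho$ small in $C^\infty(Y)$. Then $\mathcal O$ is a Baire space. For $r>1$, let $\mathcal O_r$ be the open subset of domains with principal curvatures in $(1/r,r)$. We write $d(x)=\operatorname{dist}(x,Y)$.

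**Definition 1.1.** For a solution of (1.1) and $k\in\mathbb N$, set
$$\mathcal M_k(u)=\|(1+\lambda^{2/3}d)^ku\|_{L^2(\Omega)}.$$
A family of solutions with unbounded frequencies is a *whispering gallery family* if each $\mathcal M_k$ is bounded on it.

**Theorem 1.2.** *Let $n\geq 2$. There is a dense $G_\delta$ set $\mathcal R\subset\mathcal O$ such that every $\Omega\in\mathcal R$ has a whispering gallery family. More precisely, there are $c,C>0$, a sequence $\lambda_l\to\infty$, and sets of Dirichlet frequencies*
$$\Sigma_l\subset[\lambda_l-C\lambda_l^{1/3},\ \lambda_l+C\lambda_l^{1/3}]$$
*such that*

1. *the total multiplicity of $\Sigma_l$ is at least $c\lambda_l^{\,n-5/3}$;*
2. *the normalized eigenfunctions with frequency in $\bigcup_l\Sigma_l$ form a whispering gallery family.*

Since (2) concerns whole eigenspaces, no choice of eigenbasis is involved.

**Corollary 1.3.** *Let $\Omega\in\mathcal R$. Every orthonormal eigenbasis has a subsequence $u_j$, with frequencies $\lambda_j$, such that*

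1. *$\|u_j\|_{L^2(\{d>\lambda_j^{-2/3+\epsilon}\})}=O(\lambda_j^{-\infty})$ for every $\epsilon>0$;*
2. *$\|u_j\|_{L^p(V)}/\|u_j\|_{L^p(\Omega)}=O(\lambda_j^{-\infty})$ for $V\Subset\Omega$ and $1\le p\le\infty$;*
3. *$\|u_j\|_{L^p(\Omega)}\ge c\,\lambda_j^{\frac23(\frac12-\frac1p)}$ for $2\le p\le\infty$.*

*In particular, all weak limits of $|u_j|^2dx$ are carried by $Y$, and $\Omega$ is not quantum uniquely ergodic.*

Thus the class considered in [11] contains a residual subset of $\mathcal O$. The next theorem shows that the exponent in Theorem 1.2 is optimal.

**Theorem 1.4.** *Let $\Omega\in\mathcal O$ and $K,C_1\geq1$. An orthonormal set of eigenfunctions with frequencies in $[\lambda-K\lambda^{1/3},\lambda+K\lambda^{1/3}]$ and with $\mathcal M_1\le C_1$ has $O(\lambda^{n-5/3})$ elements.*

Theorem 1.2 follows from a statement about small random ripples on an arbitrary domain. Let $\phi_i$ be a real orthonormal basis of $L^2(Y)$ with $-\Delta_Y\phi_i=\mu_i^2\phi_i$. Define
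$$\rho_\omega=\lambda^{-N}\sum_{i\in\mathcal I}\omega_i\phi_i,\qquad \mathcal I=\{i:\ 2\lambda-4\lambda^{1/3}\le\mu_i\le3\lambda\}, \tag{1.2}$$
where the $\omega_i$ are independent and uniform on $[-1,1]$. Let $\Omega_\omega$ be the domain bounded by the graph of $\rho_\omega$.

**Theorem 1.5.** *There are positive constants $K,c,C_1,C_2,\dots$, depending only on $n$ and $r$, with the following property. Let $\Omega\in\mathcal O_r$ and $L\in\mathbb N$. Let $N\ge N_0(n,r,L)$ and $\lambda\ge\lambda_0(\Omega,L,N)$. Then, with probability at least $1-\lambda^{-L}$, the domain $\Omega_\omega$ has a set of frequencies in $[\lambda-K\lambda^{1/3},\lambda+K\lambda^{1/3}]$, of total multiplicity at least $c\lambda^{n-5/3}$, all of whose normalized eigenfunctions satisfy $\mathcal M_k\le C_k$ for $k\le L$.*

We do not know whether every domain in $\mathcal O$ has a whispering gallery family, and we treat only the Dirichlet condition.

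### 1.1. Idea of the proof

A general perturbation of the boundary separates a boundary state from an interior state, but it also couples them, and the two effects have the same order. We avoid this by using a ripple of frequency about $2\lambda$. A wave of frequency $\lambda$ has tangential momentum at most $\lambda$. The ripple can therefore only turn a gliding wave into the opposite gliding wave. For circular resonators this is known in optics as selective mode splitting [10].

We make the mechanism precise in two steps.

1. Suppose the Neumann data of an eigenfunction have a component near glancing that is not too small. We show that their square then has a component in the band (1.2). By Hadamard's formula the eigenvalue moves with $\omega$, so it usually avoids the spectrum of the unperturbed domain.
2. We construct a space $\mathcal G$ of boundary layer functions that is almost invariant under the Laplacian. To first order, the ripple does not act on quasimodes orthogonal to $\mathcal G$. Hence an eigenfunction whose eigenvalue avoids the unperturbed spectrum is close to $\mathcal G$.

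### 1.2. Outline of the paper

In Section 2 we introduce notation and tools. In Section 3 we study the frequencies of products on $Y$. In Section 4 we construct $\mathcal G$, and in Section 5 we estimate the Neumann data of quasimodes near glancing. In Section 6 we carry out the two steps above. The main theorems are proved in Section 7.

## 2. Preliminaries

### 2.1. Notation

Fix $\Omega\in\mathcal O_r$ and $K\ge1$. Let $P=-\Delta$ with domain $\mathcal D=H^2(\Omega)\cap H^1_0(\Omega)$, and let $\Lambda=\sqrt{-\Delta_Y}$. The parameter $\lambda$ is always large, and
$$h=\lambda^{-1},\qquad W=\lambda^{1/3},\qquad \mathcal J=[(\lambda-KW)^2,(\lambda+KW)^2].$$
Norms without a subscript are $L^2$ norms. A quantity is *negligible* if it is $O(\lambda^{-\infty})$.

Let $\Pi_I=\mathbf 1_I(\Lambda)$. We say that $f$ *has frequencies in $I$* if $\Pi_If=f$. We abbreviate
$$\Pi(b)=\Pi_{[\lambda+bW,\infty)},\quad \Theta_0=\Pi_{[\lambda/3,3\lambda]},\quad\Theta_1=\Pi_{[\lambda/2,2\lambda]},\quad\Theta_2=\Pi_{[2\lambda/3,3\lambda/2]}.$$
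The Weyl law $\#\{\mu_i\le\mu\}=c_n|Y|\mu^{n-1}+O(\mu^{n-2})$ of [5] gives, for fixed $b<b'$,
$$\operatorname{rank}\Pi_{[\lambda+bW,\lambda+b'W]}=\big((n-1)c_n|Y|(b'-b)+o(1)\big)\lambda^{n-5/3}. \tag{2.1}$$

### 2.2. Boundary normal coordinates

Write $x=y-t\nu(y)$ with $y\in Y$ and $0\le t\le t_0$, where $t_0$ is small. Let $S$ be the shape operator, so that $1/r<S<r$. In the collar we identify $u$ with $\det(1-tS)^{1/2}u$. This identification is unitary onto $L^2(dt\,dy)$, and it gives
$$P=-\partial_t^2+\Lambda^2+tB(t)+q(t,y),\qquad B(t)=-\operatorname{div}_Y\frac{(1-tS)^{-2}-1}{t}\nabla_Y , \tag{2.2}$$
with $q$ smooth and real. For $u\in\mathcal D$ we have $\partial_\nu u=-\partial_tu|_{t=0}$. Strict convexity gives
$$\langle B(t)v,v\rangle\ge\tfrac2r\|\Lambda v\|^2. \tag{2.3}$$
The principal symbol of $B(0)$ is $\beta(y,\xi)=2\langle S\xi,\xi\rangle$. We use the stretched variable $s=h^{-2/3}t$. We also fix a smooth cutoff $0\le\chi_0(t)\le1$, equal to $1$ near $0$ and supported in $[0,t_0/2)$.

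### 2.3. Frequency weights

For a closed set $I\subset\mathbb R$ and a fixed $\ell\in\mathbb N$, let
$$m(\mu)=\big(1+\lambda^{-1/6}\operatorname{dist}(\mu,I)\big)^{-\ell},\qquad m=m(\Lambda). \tag{2.4}$$
Then $m(\mu)=1$ on $I$, and $m(\mu)\le\lambda^{-\ell/6}$ if $\operatorname{dist}(\mu,I)\ge W$.

**Lemma 2.1.** *Let $Q$ range over a bounded subset of $\Psi^0_{1,0}(Y)$. Then $\|mQm^{-1}-Q\|=O(\lambda^{-1/6})$. Moreover, $\Pi_{I}Q\Pi_{I'}$ is negligible if $\operatorname{dist}(I,I')\ge W$.*

*Proof.* Let $\pi_k=\Pi_{[k,k+1)}$. On operators from $\operatorname{Ran}\pi_l$ to $\operatorname{Ran}\pi_k$, the map $\operatorname{ad}_\Lambda$ equals $k-l$ plus a map of norm at most $1$. The commutators $\operatorname{ad}^j_\Lambda Q$ have order $0$, so $\|\pi_kQ\pi_l\|=O(\langle k-l\rangle^{-\infty})$. We also have
$$m\pi_k=m(k)\big(1+O(\lambda^{-1/6})\big)\pi_k,\qquad |m(k)/m(l)-1|\le C\lambda^{-1/6}\langle k-l\rangle^{\ell}.$$
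Both claims follow from Schur's test. ∎

### 2.4. Boundary layer operators

Let $\operatorname{Op}_h$ be a semiclassical quantization on $Y$; see [20, Chapter 14]. Let $a(s,y,\xi;h)$ be smooth, compactly supported in $(y,\xi)$, and Schwartz in $s\ge0$, uniformly in $h$. Define $T(a):L^2(Y)\to L^2(\Omega)$ by
$$T(a)\psi=h^{-1/3}\chi_0(t)\operatorname{Op}_h\big(a(h^{-2/3}t,\cdot)\big)\psi .$$
The scalar calculus, applied for each $s$, gives
$$T(a)^*T(a')=\operatorname{Op}_h\Big(\int_0^\infty\bar aa'\,ds\Big)+O(h),\qquad \|T(a)\|\le\sup_{y,\xi}\|a\|_{L^2(ds)}+o(1), \tag{2.5}$$
and $T(a)\operatorname{Op}_h(c)=T(ac)+O(h)$. The operators $\langle s\rangle^k\operatorname{Op}_h(a(s,\cdot))$ are bounded in $\Psi^0_{1,0}(Y)$ for each $k$. Hence Lemma 2.1 also holds for $T(a)$ and $T(a)^*$.

## 3. Frequencies of Products on the Boundary

In this section we show that the top frequencies of functions on $Y$ add under multiplication, up to an error $O(W)$. We do this by restricting to geodesics, where the ordinary Fourier transform is available. For a unit speed geodesic $\gamma$ of $Y$ and $\theta\in C_c^\infty(\mathbb R)$, set
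$$\mathcal F_{\gamma,\theta}f(\tau)=\int e^{-i\tau t}\theta(t)f(\gamma(t))\,dt .$$

**Lemma 3.1.**

1. *Let $f$ have frequencies in $[0,\mu]$, with $\mu\geq1$, and let $\tau\ge\mu+\mu^{1/4}$. Then $\mathcal F_{\gamma,\theta}f(\tau)=O(\tau^{-\infty})\|f\|$, uniformly in $\gamma$ and for $\theta$ in a bounded subset of $C_c^\infty(\mathbb R)$.*
2. *There is a bounded set $\mathcal B\subset C_c^\infty((-1,1))$ such that, for $f\in C(Y)$ and $\mu_j\geq1$,*
$$|\langle f,\phi_j\rangle|\le C\mu_j^n\sup\big\{|\mathcal F_{\gamma,\theta}f(\tau)|:\ \gamma,\ \theta\in\mathcal B,\ |\tau-\mu_j|\le\mu_j^{1/4}\big\}+O(\mu_j^{-\infty})\|f\|.$$

*Proof.* Let $\psi$ be a real Schwartz function with $\psi(0)=1$ and with $\hat\psi$ supported close to $0$. We use Hörmander's parametrix for $e^{it\Lambda}$; see [5] and [16, §4.1]. It shows that the kernel of $\psi(\Lambda-\mu_j)$ is, up to $O(\langle\mu_j\rangle^{-\infty})$ in $C^\infty$, a finite sum of terms
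$$\int_0^\infty\!\!\int_{S^*_yY}e^{i\sigma\varphi(x)}a(x)\,\sigma^{n-2}\,d\xi\,d\sigma . \tag{3.1}$$
Here $\varphi=\varphi_{y,\xi}$ is smooth near $y$, with $|\nabla\varphi|=1$ and $\varphi(y)=0$. The amplitude $a=a_{y,\xi,\sigma}$ is supported in a small neighborhood of $y$, and all its derivatives are $O(\langle\sigma-\mu_j\rangle^{-\infty})$. For $n=2$ the same holds with $\varphi$ equal to signed arclength.

We first prove (1). Since $\phi_j=\psi(\Lambda-\mu_j)\phi_j$ and only $O(\mu^{n-1})$ indices occur, it suffices to estimate $\mathcal F_{\gamma,\theta}$ of (3.1) in the variable $x$, for $\mu_j\le\mu$. The smooth remainder contributes $O(\tau^{-\infty})$. Since $\tau-\mu\ge c\tau^{1/4}$, so does the region $\sigma\ge(\tau+\mu)/2$.

In the remaining region, the phase $\Phi(t)=\tau t-\sigma\varphi(\gamma(t))$ satisfies
$$\Phi'=\tau-\sigma+\tfrac\sigma2|w|^2\ge c\tau^{1/4},\qquad w=\nabla\varphi(\gamma)-\dot\gamma .$$
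The Hessian of $\varphi$ annihilates $\nabla\varphi$, so $D_tw=-(\operatorname{Hess}\varphi)w$. It follows that $|\partial_t^k|w|^2|\le C_k|w|^2$, and hence $|\Phi^{(k+1)}|\le C_k\Phi'$. Repeated integration by parts proves (1).

Now we prove (2). We have $|\langle f,\phi_j\rangle|\le C\sup_y|\psi(\Lambda-\mu_j)f(y)|$. By self-adjointness and (3.1), the last quantity is a superposition of integrals $\int e^{-i\sigma\varphi}\bar af\,dx$. Those with $|\sigma-\mu_j|>\mu_j^{1/4}$ contribute $O(\mu_j^{-\infty})\|f\|$. The integral curves of $\nabla\varphi$ are unit speed geodesics $\gamma_z$, indexed by $z\in\{\varphi=0\}$, with $\varphi(\gamma_z(t))=t$. In the coordinates $(t,z)$ each remaining integral equals $\int\mathcal F_{\gamma_z,\theta_z}f(\sigma)\,dz$, where $\theta_z$ lies in a fixed bounded set. ∎

**Proposition 3.2.**

1. *Let $f$ and $g$ have frequencies in $[0,\lambda+b_1W]$ and $[0,\lambda+b_2W]$, with $b_1,b_2\in\mathbb R$ fixed. Then the part of $fg$ with frequencies at least $2\lambda+(b_1+b_2+1)W$ is $O(\lambda^{-\infty})\|f\|\|g\|$ in $C(Y)$.*
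2. *For $b,p>0$ there is $p'=p'(n,b,p)$ with the following property. If $f$ has frequencies in $[0,\lambda+bW]$, $\|f\|\le1$ and $\|\Pi(-1)f\|\ge\lambda^{-p}$, then $|\langle f^2,\phi_i\rangle|\ge\lambda^{-p'}$ for some $i\in\mathcal I$.*

With a margin $\epsilon\lambda$ in place of $W$, part (1) is due to Wyman [18]. Part (2) is a quantitative form of the Titchmarsh convolution theorem for a square.

*Proof.* For (1), let $\theta\in\mathcal B$ and take $\tilde\theta\in C_c^\infty$ equal to $1$ on $[-1,1]$. Then
$$2\pi\mathcal F_{\gamma,\theta}(fg)=\mathcal F_{\gamma,\theta}f*\mathcal F_{\gamma,\tilde\theta}g.$$
Evaluate this at $\tau\ge2\lambda+(b_1+b_2+\frac12)W$. At each point of the convolution integral, Lemma 3.1(1) applies to one factor, and the other factor is polynomially bounded in $\lambda$. So the convolution is negligible. By Lemma 3.1(2), the coefficients $\langle fg,\phi_j\rangle$ in question are negligible for $\mu_j\le\lambda^2$. Frequencies above $\lambda^2$ are handled by the bound $\|fg\|_{H^k}\le C_k\lambda^{k+n}\|f\|\|g\|$, with $k$ arbitrary.

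For (2), some $\mu_j\ge\lambda-W$ has $|\langle f,\phi_j\rangle|\ge\lambda^{-p-n}$. Lemma 3.1(2) provides $\gamma$, $\theta\in\mathcal B$ and $\tau\ge\lambda-\frac54W$ such that the Fourier coefficients $c_k$ on $[-\pi,\pi]$ of
$$F(t)=e^{-i\tau t}\theta(t)f(\gamma(t))$$
satisfy $|c_0|\ge\lambda^{-q}$ and $\sum|c_k|\le C\|F\|_{C^1}\le\lambda^q$, for some $q=q(n,p)$. By Lemma 3.1(1), $\sum_{k>(b+2)W}|c_k|$ is negligible. For $|z|\ge1$, set
$$G(z)=\sum_{k\le(b+2)W}c_kz^k,\qquad G(z)^2=\sum_{l\le2(b+2)W}d_lz^l .$$
Choose $R>1$ with $R^W=\lambda^{4q+1}$. Since $c_0$ is the mean of $G$ on $|z|=R$,
$$\lambda^{-2q}\le\max_{|z|=R}|G|^2\le\lambda^{2q}R^{-W}+\lambda R^{2(b+2)W}\max_{l\ge-W}|d_l| .$$
Hence $|d_l|\ge\lambda^{-q'}$ for some $l\ge-W$, where $q'=q'(n,b,p)$.

Up to a negligible error, $2\pi d_l=\mathcal F_{\gamma,\theta^2}(f^2)(2\tau+l)$, and $2\tau+l\ge2\lambda-\frac72W$. The frequencies of $f^2$ below $2\lambda-4W$ contribute negligibly by Lemma 3.1(1), and those above $3\lambda$ do so by part (1). Thus
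$$\sum_{i\in\mathcal I}|\langle f^2,\phi_i\rangle|\,\|\phi_i\|_\infty\ge c\lambda^{-q'}.$$
Both $\#\mathcal I$ and $\|\phi_i\|_\infty$ are $O(\lambda^n)$, so the claim follows. ∎

## 4. Gallery Space as an Almost Invariant Subspace

In this section we separate the normal variable to all orders in the boundary layer. Airy reductions of this type appear in [13, 15]. We give a direct construction of the version that we need.

For $\xi\ne0$, the Dirichlet operator $-\partial_s^2+s\beta(y,\xi)$ on $s>0$ has simple eigenvalues $\zeta_j\beta^{2/3}$, where $-\zeta_j$ are the zeros of the Airy function. Its normalized eigenfunctions are
$$\alpha_j(s,y,\xi)=\beta^{1/6}\operatorname{Ai}(\beta^{1/3}s-\zeta_j)/|\operatorname{Ai}'(-\zeta_j)|,\qquad j\ge1 .$$
Fix $\kappa_0\in C_c^\infty((\frac15,5);[0,1])$ equal to $1$ near $[\frac14,4]$.

**Lemma 4.1.** *For each $j$ there are operators*
$$A_j=T(a^j):L^2(Y)\to\mathcal D,\qquad H_j=\Lambda^2+\lambda^{4/3}\operatorname{Op}_h(z^j),$$
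*where $a^j=\kappa_0(|\xi|)\alpha_j+O(h^{1/3})$ and $z^j$ is bounded in $C_c^\infty(T^*Y)$, such that $(PA_j-A_jH_j)\Theta_0$ is negligible.*

*Proof.* We drop $j$ and first work with formal symbols over $\xi\neq0$. We seek $a\sim\sum h^{k/3}a_k$ and $z\sim\sum h^{k/3}z_k$, with $a_k$ Schwartz in $s$ and zero at $s=0$. Write $A=\operatorname{Op}_h(a(s))$. By (2.2), the equation $h^{4/3}(PA-AH)=0$ reads
$$h^{-2/3}[h^2\Lambda^2,A]+\big(-\partial_s^2+s\,h^2B(h^{2/3}s)+h^{4/3}q\big)A-A\operatorname{Op}_h(z)=0 .$$
The first term is $O(h^{1/3})$. After Taylor expansion of $B$ and $q$ in $t=h^{2/3}s$, the left side is a series in $h^{1/3}$ with Schwartz coefficients. Its leading term vanishes for $a_0=\alpha_j$ and $z_0=\zeta_j\beta^{2/3}$. At order $h^{k/3}$ we must solve
$$(-\partial_s^2+s\beta-z_0)a_k=z_ka_0+F_k ,$$
where $F_k$ is determined by the earlier terms. We take $z_k=-\langle F_k,a_0\rangle_{L^2(ds)}$. Since $z_0$ is a simple eigenvalue, there is a unique Dirichlet solution $a_k\perp a_0$. It is Schwartz in $s$ and smooth in $(y,\xi)$.

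Finally we multiply all terms by $\kappa_0(|\xi|)$ and take Borel sums. The error caused by $\kappa_0$ is microsupported away from $\frac14\le|\xi|\le4$. The error caused by $\chi_0$ is negligible by the decay in $s$. ∎

For $M\in\mathbb N$, we define the *gallery space*
$$\mathcal G=\sum_{j\le M}A_j\operatorname{Ran}\Theta_0\subset L^2(\Omega),$$
and we denote by $\Pi_{\mathcal G}$ the orthogonal projection onto it. By (2.5),
$$A_i^*A_j\Theta_0=\delta_{ij}\Theta_0+O(h^{1/3}). \tag{4.1}$$
On the support of $\kappa_0$, the function $\beta$ lies in a compact subinterval of $(0,\infty)$ depending only on $r$. So (2.5) and (4.1) give, for each $k$ and all large $\lambda$,
$$\|(1+\lambda^{2/3}d)^kw\|\le C(k,M,r)\|w\|,\qquad w\in\mathcal G. \tag{4.2}$$

**Proposition 4.2.** *Fix $p>0$. If $E\in\mathcal J$ and $\operatorname{dist}(E,\operatorname{spec}P)\ge\lambda^{-p}$, then $(1-\Pi_{\mathcal G})(P-E)^{-1}A_j\Theta_1$ is negligible for $j\le M$.*

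*Proof.* Suppose that $\psi\in\operatorname{Ran}\Theta_0$ and $g\in\operatorname{Ran}\Theta_1$ satisfy
$$\Theta_0(H_j-E)\psi=g. \tag{4.3}$$
Take the weight (2.4) for $I=[0,2\lambda/5]\cup[5\lambda/2,\infty)$. On $[\lambda/2,2\lambda]$ we have $m(\mu)\le\lambda^{-\ell/6}$, and elsewhere $|\mu^2-E|\ge\lambda^2/2$. Applying $m$ to (4.3) and using Lemma 2.1, we get
$$\|m\psi\|\le Ch^{2/3}\|m\psi\|+C\lambda^{-\ell/6}(\|\psi\|+\|g\|).$$
Since $\ell$ is arbitrary, $\Pi_I\psi=O(\lambda^{-\infty})(\|\psi\|+\|g\|)$. By Lemma 2.1, the same bound holds for $(1-\Theta_0)H_j\psi$. Lemma 4.1 now gives
$$(P-E)A_j\psi=A_jg+O(\lambda^{-\infty})(\|\psi\|+\|g\|). \tag{4.4}$$
With (4.1) and the assumption on $E$, this implies $\|\psi\|\le C\lambda^p\|g\|$.

Taking $g=0$, we see that $\Theta_0(H_j-E)$ is injective on the finite dimensional space $\operatorname{Ran}\Theta_0$. So (4.3) is solvable for every $g\in\operatorname{Ran}\Theta_1$. Then (4.4) gives $(P-E)^{-1}A_jg=A_j\psi+O(\lambda^{-\infty})\|g\|$, and $A_j\psi\in\mathcal G$. ∎

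## 5. Neumann Data near Glancing

We next relate the behavior of a quasimode in the boundary layer to the top frequencies of its Neumann data.

**Proposition 5.1.** *There is $M=M(K,r)$ with the following property. Let $\delta=\lambda^{-p}$ with $p>0$ fixed. Let $E\in\mathcal J$, and let $u\in\mathcal D$ satisfy $\|u\|\le1$ and $\|(P-E)u\|\le\delta$. Then the following hold for large $\lambda$.*

1. *We have $\|\Pi(K+2)u\|_{L^2(\{t<t_0/2\})}\le C\delta$ and $\|\Pi(K+2)\partial_\nu u\|\le\lambda^2\delta^{1/4}$.*
2. *If $\|\Theta_1A_j^*u\|\le\delta$ for all $j\le M$, then $\|\Pi(-K-7)\partial_\nu u\|\le\lambda^2\delta^{1/4}$.*
3. *If $\|\Pi(-1)\partial_\nu u\|\le\delta$, then $\|\Pi_{[\lambda,\lambda+W]}u\|_{L^2(\{s<1\})}\le C\delta$.*

*Proof.* Elliptic regularity gives $\|u\|_{H^2}+\|\partial_\nu u\|\le C\lambda^2$. We use weights (2.4) with $\ell\ge6p+13$. In the collar, $v=mu$ solves
$$-\partial_t^2v+(\Lambda^2-E)v+t\,mBm^{-1}v+mqm^{-1}v=m(P-E)u. \tag{5.1}$$

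*An energy estimate.* Take $I=[\lambda+bW,\infty)$, where $b=K+2$ for (1) and $b=-K-7$ for (2). Set $\chi=(1-t/t_0)_+^\ell$ and $w=\chi v$. Write $B=\langle\Lambda\rangle Q\langle\Lambda\rangle$ with $Q$ of order $0$. Then Lemma 2.1 and (2.3) give
$$\operatorname{Re}\langle mBm^{-1}f,f\rangle\ge\tfrac1r\|\Lambda f\|^2-\|f\|^2 .$$
We pair (5.1) with $\chi^2v$ and take real parts:
$$\|\partial_tw\|^2+\langle(\Lambda^2-E)w,w\rangle+\tfrac1r\|t^{1/2}\Lambda w\|^2\le\|\chi'v\|^2+C\|w\|^2+\delta\|w\|.$$
Here $|\chi'|\le\lambda^{1/6}\chi+C\lambda^{-(\ell-1)/6}$ and $\|(1-\Pi(b-1))w\|\le\lambda^{-\ell/6}\le\delta/\lambda$. Let $L_0=-\partial_s^2+s/(2r)$, with the Dirichlet condition at $s=0$. Dividing by $\lambda^{4/3}$, we obtain
$$\langle L_0w,w\rangle+\lambda^{-4/3}\langle(\Lambda^2-E)\Pi(b-1)w,w\rangle\le o(1)\|w\|^2+C\delta^2 . \tag{5.2}$$

For both (1) and (2) it suffices to prove $\|w\|\le C\delta$. Indeed, the interpolation inequality on the half line then gives
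$$\|\Pi(b)\partial_\nu u\|\le\|\partial_tw(0)\|\le C\|w\|^{1/4}\|\partial_t^2w\|^{3/4}\le C\lambda^{3/2}\delta^{1/4}.$$

*Proof of (1).* On $\operatorname{Ran}\Pi(K+1)$ we have $\Lambda^2-E\ge2\lambda^{4/3}$. So (5.2) gives $\|w\|\le C\delta$.

*Proof of (2).* On $\operatorname{Ran}\Pi(-K-8)$ we have $\Lambda^2-E\ge-(4K+16)\lambda^{4/3}$. On frequencies above $3\lambda/2$ we have $\Lambda^2-E\ge\lambda^2$. With $D=4K+17$, (5.2) gives
$$\langle L_0w,w\rangle+\lambda^{2/3}\|(1-\Theta_2)w\|^2\le D\|w\|^2+C\delta^2 . \tag{5.3}$$

Let $e_1,e_2,\dots$ be the real normalized eigenfunctions of $L_0$, and set $T_i\psi=h^{-1/3}e_i(s)\psi$. Choose $R\geq1$ such that all eigenvalues with index greater than $R$ exceed $4D$. Then (5.3) implies
$$\tfrac12\|w\|^2\le\sum_{i\le R}\|\Theta_2T_i^*w\|^2+C\delta^2 . \tag{5.4}$$

Let $c_{ij}(y,\xi)=\langle e_i,\alpha_j\rangle_{L^2(ds)}$. For each value of $\beta$, the $\alpha_j$ form an orthonormal basis. By Dini's theorem there is $M=M(K,r)$ such that
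$$\Big\|e_i-\sum_{j\le M}c_{ij}\alpha_j\Big\|_{L^2(ds)}\le\frac1{4\sqrt R}\qquad\text{for }i\le R,\quad \tfrac14\le|\xi|\le4 .$$
Take $\kappa\in C_c^\infty((\frac14,4);[0,1])$ equal to $1$ on $[\frac12,2]$. By (2.5),
$$\Big\|\Big(T_i-\sum_{j\le M}A_j\operatorname{Op}_h(\kappa(|\xi|) c_{ij})\Big)\Theta_2\Big\|\le\frac1{3\sqrt R}.$$
We take adjoints and insert the result in (5.4). Since $1/3<1/\sqrt2$,
$$\|w\|\le C\sum_{j\le M}\|A_j^*w\|+C\delta . \tag{5.5}$$

It remains to bound $A_j^*w$. By Lemma 2.1 and (5.3),
$$\|(1-\Theta_1)A_j^*w\|\le o(1)\|w\|+C\delta .$$
On the support of $\chi_0$ we have $\chi^{-1}-1=O(t)$, and $\|tA_j\|=O(h^{2/3})$. So Lemma 2.1 also gives
$$mA_j^*u=(mA_j^*\chi^{-1}m^{-1})w=A_j^*w+o(1)\|w\| .$$
By the hypothesis of (2), $\|\Theta_1A_j^*w\|\le\delta+o(1)\|w\|$. Now (5.5) gives $\|w\|\le C\delta$.

*Proof of (3).* Take $I=[\lambda,\lambda+W]$. If $\operatorname{dist}(\mu,I)\le W$, then $|\mu^2-E|\le C\lambda^{4/3}$. Otherwise $(\mu^2+\lambda^2)m(\mu)\le C\lambda^{2-\ell/6}\le\delta$. Write $B=Q\langle\Lambda\rangle^2$ and use Lemma 2.1. For $0\le s\le1$, equation (5.1) gives
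$$\|\partial_s^2v(s)\|_{L^2(Y)}\le C\|v(s)\|_{L^2(Y)}+g(s),\qquad\int_0^1g\,ds\le C\delta .$$
Moreover $v(0)=0$, and $\|\partial_sv(0)\|\le\|m\partial_\nu u\|\le C\delta$. Gronwall's inequality gives $\|v(s)\|_{L^2(Y)}\le C\delta$ for $s\le1$. ∎

## 6. Upgrade Quasimodes to Eigenfunctions

Fix $\vartheta\in C_c^\infty((0,1))$ with $\|\vartheta\|=1$. In this section and in the proof of Theorem 1.5 we take
$$K=2\big(\|\vartheta''\|+2r+3\big), \tag{6.1}$$
and we define $\mathcal G$ using the number $M$ from Proposition 5.1. We set $\varepsilon=\lambda^{-N}$, with $N$ large. The symbol $\lambda^*$ stands for a power of $\lambda$ whose exponent may change from line to line but **depends only on $n$ and $r$**.

### 6.1. The perturbed operator

Let $X_i=\chi_0(t)\phi_i(y)\nu(y)$ and $\Phi_\omega=\mathrm{Id}+\varepsilon\sum_{i\in\mathcal I}\omega_iX_i$. Then $\Phi_\omega$ is a diffeomorphism of $\bar\Omega$ onto $\bar\Omega_\omega$, and $\|\Phi_\omega-\mathrm{Id}\|_{C^3}\le\varepsilon\lambda^*$. We transfer the Dirichlet Laplacian of $\Omega_\omega$ to $\Omega$ by the unitary map $v\mapsto(\det D\Phi_\omega)^{1/2}\,v\circ\Phi_\omega$. This gives a self-adjoint operator $P_\omega$ with domain $\mathcal D$ and real coefficients.

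The coefficients of $P_\omega$ are analytic functions of the derivatives of $\Phi_\omega$ up to order three. Hence, in the norm of operators $\mathcal D\to L^2$,
$$\partial_{\omega_i}P_\omega=\varepsilon V_i+O(\varepsilon^2\lambda^*),\qquad\partial^2_{\omega_i}P_\omega=O(\varepsilon^2\lambda^*),\qquad V_i=O(\lambda^*). \tag{6.2}$$
Here $V_i=[Z_i,-\Delta]$ and $Z_i=X_i\cdot\nabla+\frac12\operatorname{div}X_i$. For $u,v\in\mathcal D$ and real $E$, Green's identity gives Hadamard's formula in the form
$$\langle V_iu,v\rangle=-\int_Y\phi_i\,\partial_\nu u\,\partial_\nu\bar v-\langle(P-E)u,Z_iv\rangle-\langle Z_iu,(P-E)v\rangle . \tag{6.3}$$

Let $u$ be a normalized eigenfunction of $P_\omega$ with eigenvalue $E\in\mathcal J$. By (6.2) and Proposition 5.1(1),
$$\|u\|_{H^2}\le C\lambda^2,\qquad\|(P-E)u\|\le\varepsilon\lambda^*,\qquad\|\Pi(K+2)\partial_\nu u\|\le\varepsilon^{1/4}\lambda^* . \tag{6.4}$$

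### 6.2. Glancing eigenvalues avoid the unperturbed spectrum

**Definition 6.1.** An eigenvalue $E\in\mathcal J$ of $P_\omega$ is *glancing* if it has a real normalized eigenfunction $u$ with $\|\Pi(-1)\partial_\nu u\|>\lambda^{-n}$.

The next proposition is an estimate of Wegner type [17]. As in [4], it uses the speed of the eigenvalues to limit the time they spend in a small set.

**Proposition 6.2.** *There is $c_0=c_0(n,r)$ such that, for $0<\eta\le1$, the following holds with probability at least $1-\lambda^{c_0}\eta/\varepsilon$. Every glancing eigenvalue of $P_\omega$ has distance at least $\eta$ from $\operatorname{spec}P$.*

*Proof.* Let $E_j(\omega)$ be the ordered eigenvalues of $P_\omega$. Only indices $j\le C\lambda^n$ are relevant. The $E_j$ are Lipschitz, so they are all differentiable at almost every $\omega$.

By first order perturbation theory [6, Chapter VII], the one-sided derivatives in $\omega_i$ at a multiple eigenvalue are the eigenvalues of $\partial_{\omega_i}P_\omega$ compressed to the eigenspace. They occur in increasing order on the right and in decreasing order on the left. At a point of differentiability they therefore coincide. So at such a point $\partial_{\omega_i}E_j=\langle\partial_{\omega_i}P_\omega u,u\rangle$ for every normalized eigenfunction $u$ of $E_j$.

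Suppose in addition that $E_j$ is glancing, and let $u$ be as in Definition 6.1. Put $f=(1-\Pi(K+2))\partial_\nu u$. Since $u$ is real, (6.2)–(6.4) give
$$\partial_{\omega_i}E_j=-\varepsilon\langle f^2,\phi_i\rangle+O(\varepsilon^{5/4}\lambda^*).$$
For $N$ large, Proposition 3.2(2) applies to $\lambda^{-3}f$ with $b=K+2$ and $p=n+4$. Hence there is $c_1=c_1(n,r)$ such that
$$|\partial_{\omega_i}E_j|\ge\varepsilon\lambda^{-c_1}\quad\text{for some }i\in\mathcal I. \tag{6.5}$$

Now fix $i$, $j$, and all variables except $\omega_i$. The sum $E_1+\dots+E_j$ is the minimum of $\sum_l\langle P_\omega v_l,v_l\rangle$ over orthonormal $j$-tuples in $\mathcal D$ with $\|v_l\|_{H^2}\le C\lambda^2$. By (6.2), each competing function has first and second derivatives bounded by $\varepsilon\lambda^*$. So the sum is $\varepsilon\lambda^*$-Lipschitz, and it becomes concave after subtracting $\varepsilon\lambda^*\omega_i^2$. Taking the difference of two consecutive sums, we see that the right derivative of $E_j$ has total variation at most $\varepsilon\lambda^*$.

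We can therefore split $[-1,1]$, up to finitely many points, into at most $\lambda^*$ intervals on each of which this derivative oscillates by at most $\frac12\varepsilon\lambda^{-c_1}$. If such an interval contains a point where $|\partial_{\omega_i}E_j|\geq\varepsilon\lambda^{-c_1}$, then $E_j$ is monotone on it, with speed at least $\frac12\varepsilon\lambda^{-c_1}$. For any $E^0\in\mathbb R$, Fubini's theorem gives
$$\mathbb P\big(|\partial_{\omega_i}E_j|\ge\varepsilon\lambda^{-c_1},\ |E_j-E^0|<\eta\big)\le\lambda^*\eta/\varepsilon .$$
We sum over $i\in\mathcal I$, over $j\le C\lambda^n$, and over the $O(\lambda^n)$ eigenvalues $E^0\le2\lambda^2$ of $P$. Together with (6.5), this proves the proposition. ∎

### 6.3. Non-resonant eigenfunctions lie near the gallery space

**Proposition 6.3.** *Let $\eta=\varepsilon\lambda^{-c_0-L}$. Let $E\in\mathcal J$ be an eigenvalue of $P_\omega$ with $\operatorname{dist}(E,\operatorname{spec}P)\ge\eta$. Then every normalized eigenfunction $u$ of $E$ satisfies*
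$$\|(1-\Pi_{\mathcal G})u\|^2\le\varepsilon^{1/4}\lambda^L\lambda^* .$$

*Proof.* Set $u'=(1-\Pi_{\mathcal G})u$ and $v=\eta(P-E)^{-1}u'$. Then $\|v\|\le1$ and $\|(P-E)v\|\le\eta\le\varepsilon$. Taking adjoints in Proposition 4.2, we see that $\Theta_1A_j^*v$ is negligible for $j\le M$. So Proposition 5.1(2) gives
$$\|\Pi(-K-7)\partial_\nu v\|\le\lambda^2\varepsilon^{1/4}.$$

Together with (6.4), this shows the following. Up to errors of norm $\varepsilon^{1/4}\lambda^*$, the functions $\partial_\nu u$ and $\partial_\nu\bar v$ have frequencies at most $\lambda+(K+2)W$ and $\lambda-(K+7)W$, respectively. Since $\mu_i\ge2\lambda-4W$ for $i\in\mathcal I$, Proposition 3.2(1) yields
$$\Big|\int_Y\phi_i\,\partial_\nu u\,\partial_\nu\bar v\Big|\le\varepsilon^{1/4}\lambda^*,\qquad i\in\mathcal I .$$
By (6.3), the same bound holds for $\langle V_iu,v\rangle$. Finally, by (6.2),
$$\eta\|u'\|^2=\langle u,(P-E)v\rangle=\langle(P-P_\omega)u,v\rangle=-\varepsilon\sum_{i\in\mathcal I}\omega_i\langle V_iu,v\rangle+O(\varepsilon^2\lambda^*).$$
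The right side is $O(\varepsilon^{5/4}\lambda^*)$, and we divide by $\eta$. ∎

## 7. Proof of Main Theorems

*Proof of Theorem 1.5.* Take $\eta=\varepsilon\lambda^{-c_0-L}$. By Proposition 6.2, with probability at least $1-\lambda^{-L}$, Proposition 6.3 applies to every glancing eigenvalue. If $N\ge N_0(n,r,L)$, all normalized eigenfunctions of these eigenvalues satisfy $\|(1-\Pi_{\mathcal G})u\|\le\lambda^{-L}$. By (4.2), for $k\le L$ and large $\lambda$,
$$\|(1+\lambda^{2/3}d)^ku\|\le C(k,M,r)+1 .$$
We have $\operatorname{dist}(\Phi_\omega(x),\partial\Omega_\omega)\le2d(x)$. So the corresponding eigenfunctions of $\Omega_\omega$ satisfy $\mathcal M_k\le C_k$, where $C_k=4^k(C(k,M,r)+1)$.

It remains to count the glancing eigenvalues. Consider the space
$$\mathcal T=\{\vartheta(s)\psi(y):\ \psi\in\operatorname{Ran}\Pi_{[\lambda,\lambda+W]}\}\subset\mathcal D .$$
The Gauss map gives $|Y|\ge r^{1-n}|S^{n-1}|$. So by (2.1), $\dim\mathcal T\ge2c\lambda^{n-5/3}$ with $c=c(n,r)>0$. For $w\in\mathcal T$, (2.2), (6.1) and (6.2) give
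$$\|(P_\omega-\lambda^2)w\|\le\big(\|\vartheta''\|+2+2r+o(1)\big)\lambda^{4/3}\|w\|\le\tfrac K2\lambda^{4/3}\|w\|.$$
Outside $\mathcal J$ we have $|E-\lambda^2|\ge K\lambda^{4/3}$. Hence $\|\mathbf 1_{\mathcal J}(P_\omega)w\|^2\ge\frac34\|w\|^2$. Let $u_j$ be a real orthonormal eigenbasis of $P_\omega$, and let $\Pi_{\mathcal T}$ be the orthogonal projection onto $\mathcal T$. Summing over an orthonormal basis of $\mathcal T$, we get
$$\sum_{E_j\in\mathcal J}\|\Pi_{\mathcal T}u_j\|^2\ge\tfrac34\dim\mathcal T .$$

If $E_j$ is not glancing, then $\|\Pi_{\mathcal T}u_j\|\le C\lambda^{-n}$ by (6.4) and Proposition 5.1(3). There are $O(\lambda^n)$ such terms, so their total is $o(1)$. Each remaining term is at most $1$. Therefore the glancing eigenvalues have total multiplicity at least $\frac12\dim\mathcal T$. ∎

*Proof of Theorem 1.2.* Fix an integer $r\ge2$, and take the constants of Theorem 1.5. For $l\in\mathbb N$, let $\mathcal U_{r,l}$ be the set of $\Omega\in\mathcal O_r$ for which there are $\lambda>l$ and a set $\Sigma$ of frequencies such that

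- $|\sigma-\lambda|<2K\lambda^{1/3}$ for all $\sigma\in\Sigma$;
- the total multiplicity of $\Sigma$ is at least $c\lambda^{n-5/3}$;
- all normalized eigenfunctions with frequency in $\Sigma$ satisfy $\mathcal M_k<2C_k$ for $k\le l$.

This set is open. Indeed, after transfer to a fixed domain, the resolvent depends norm continuously on $\Omega$. Under a small perturbation, each eigenvalue splits into nearby eigenvalues with the same total multiplicity. Their normalized eigenfunctions are $L^2$-close to the compact unit sphere of the original eigenspace.

The set $\mathcal U_{r,l}$ is also dense in $\mathcal O_r$. This follows from Theorem 1.5 with $L=l$, because $\|\rho_\omega\|_{C^k}=O(\lambda^{k+2n-N})$ and $N$ can be taken arbitrarily large.

Thus $\mathcal U_{r,l}\cup(\mathcal O\setminus\overline{\mathcal O_r})$ is open and dense in $\mathcal O$. Let $\mathcal R$ be the intersection of these sets over all $r$ and $l$. Any $\Omega\in\mathcal R$ lies in some $\mathcal O_r$, and hence in $\mathcal U_{r,l}$ for every $l$. This provides $\lambda_l$ and $\Sigma_l$. For fixed $k$, the bound $\mathcal M_k<2C_k$ holds on $\Sigma_l$ for all $l\ge k$, and only finitely many frequencies remain. ∎

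*Proof of Corollary 1.3.* Take the elements of the basis with frequency in $\bigcup_l\Sigma_l$. The norm in (1) is at most $\lambda_j^{-k\epsilon}\mathcal M_k(u_j)$ for every $k$. Part (2) follows from (1), interior elliptic estimates, and the bound $\|u_j\|_{L^1}\ge\|u_j\|_{L^\infty}^{-1}\ge c\lambda_j^{-n}$. For (3), the bound on $\mathcal M_1$ shows that half of the mass of $u_j$ lies in a set of volume $O(\lambda_j^{-2/3})$. Hölder's inequality on this set gives the claim. ∎

*Proof of Theorem 1.4.* Let $u$ be one of the eigenfunctions, with eigenvalue $E\in\mathcal J$. Let $\tilde d$ be a smooth function on $\bar\Omega$ comparable to $d$. The bound on $\mathcal M_1$ gives
$$\int\tilde d\,|\nabla u|^2=E\int\tilde d\,|u|^2+\tfrac12\int(\Delta\tilde d)|u|^2=O(\lambda^{4/3}). \tag{7.1}$$
Set $w=\chi_0u$ and $G=(P-E)w$. Then $\|w\|=1-o(1)$. Also $\|G\|=O(\lambda^{2/3})$ by (7.1), because $G$ is supported away from $Y$.

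We pair the equation for $w$ with $2t\partial_tw+w$ and use (2.2) and (7.1):
$$2\|\partial_tw\|^2=\big\langle t\,[\partial_t(tB+q)]\,w,w\big\rangle+\operatorname{Re}\langle G,2t\partial_tw+w\rangle=O(\lambda^{4/3}).$$
Thus $\langle L_0w,w\rangle=O(1)$, with $L_0$ as in Section 5. Pairing the equation with $w$ now gives $\langle(E-\Lambda^2)w,w\rangle=O(\lambda^{4/3})$.

By Proposition 5.1(1) and interpolation with the $H^2$ bound, $\langle\Lambda\rangle\Pi(K+2)w$ is negligible. On the remaining frequencies, the operator $(\lambda+(K+2)W)^2-\Lambda^2$ is nonnegative. We apply Chebyshev's inequality to this operator and to $L_0$. It gives constants $R'$ and $K'$, independent of $u$ and $\lambda$, such that the projection of $w$ onto
$$\mathcal Z=\sum_{i\le R'}T_i\operatorname{Ran}\Pi_{[\lambda-K'W,\lambda+K'W]}$$
has squared norm at least $\frac12$. By Bessel's inequality, an orthonormal set of such eigenfunctions has at most $2\dim\mathcal Z$ elements. By (2.1), $\dim\mathcal Z=O(\lambda^{n-5/3})$. ∎
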